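\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\MSpin}{\mathit{MSpin}}
\newcommand{\MSO}{\mathit{MSO}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\co}{\colon\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newenvironment{demo}{\par\noindent{\em Proof}. }{$\square$\par\medskip}
\newenvironment{defn}{\begin{defin}\em}{\end{defin}}
\newenvironment{quest}{\begin{question}\em}{\end{question}}
\newenvironment{rem}{\begin{remk}\em}{\end{remk}}
\numberwithin{equation}{section}
\begin{document}
\title{Manifolds with singularities and\\ the homotopy invariance of\\ negative Yamabe invariants}
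\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in dimensions $n\ge5$ the negative part of the Yamabe invariant of a closed manifold is a homotopy invariant. It is determined by the fundamental group $\pi$, the first two Stiefel--Whitney classes, and the image of the fundamental class in the homology of $\pi$. In particular, every inessential manifold of dimension at least $5$ has non-negative Yamabe invariant. These statements are false in dimension $4$. The proof uses manifolds with singularities to show that a bordism class which vanishes in ordinary homology has a representative with an $F$-structure. Applications are given to abelian, finite and hyperbolic fundamental groups.
\end{abstract}

\section{Introduction}\label{sec:intro}

Manifolds with singularities in the sense of Sullivan and Baas \cite{Baas} are a device for setting chosen bordism classes equal to zero. In the study of positive scalar curvature one chooses classes which carry such metrics, and so reduces the existence problem from spin bordism to connective real $K$-theory. This method goes back to Stolz and Jung (see \cite{RS}) and was developed by Botvinnik \cite{Bot}, F\"uhring \cite{Fu} and Hanke \cite{Ha}. Rosenberg \cite{Ros} worked out the index theory of the two most elementary singularities, $\bZ/k$ and the non-bounding circle $\eta$. The reduction cannot be continued to ordinary homology, because the Dirac operator detects $\eta$ and the K3 surface. Recently the Dirac class has been shown to give an obstruction for every fundamental group \cite{MWXYZ}.

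When $M^n$ has no metric of positive scalar curvature, its Yamabe invariant $Y(M)\le0$ measures how much negative scalar curvature is unavoidable. In dimension $4$ this number depends on the smooth structure, and can be negative when $M$ is simply connected \cite{LeB}. For $n\ge5$ it is a bordism invariant over the fundamental group (\cite{PY}, see also \cite{ADH}). In this range Petean \cite{Pe} proved that $Y(M)\ge0$ if $M$ is simply connected, and Botvinnik and Rosenberg \cite{BR} treated fundamental groups of odd order with abelian Sylow subgroups. In the other direction, the recent preprint \cite{OAI} shows that $Y(M)<0$ if $M$ has positive simplicial volume. To our knowledge it has remained open whether, in high dimensions, a negative Yamabe invariant can detect anything about the smooth structure.

We prove that it cannot. For $n\ge5$, the number $\min(Y(M),0)$ depends only on $\pi=\pi_1(M)$, on $w_1$ and $w_2$, and on the image of the fundamental class in $H_n(\pi)$ (Theorem \ref{thm:main}). There is no hypothesis on $\pi$, on orientability or on spin structures. This has several consequences. First, $\min(Y(M),0)$ is a homotopy invariant. Secondly, Petean's theorem extends to all inessential manifolds. Thirdly, $Y(M)\ge0$ for spin manifolds, and for oriented manifolds with non-spin universal cover, whenever $\pi$ is abelian or is finite with abelian Sylow subgroups. The order of $\pi$ may be even.

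The reason is that for this problem the entire coefficient ring in positive degrees can be set equal to zero. We show that the kernel of the map from bordism to ordinary homology consists of manifolds with local torus actions (Corollary \ref{cor:kernel}), and these collapse by a theorem of Paternain and Petean \cite{PP}. The idea of using collapse where positive scalar curvature is unavailable is Petean's, and its extension to Toda brackets is due to \cite{BR}. Our statement is modeled on the homological invariance of minimal entropy and systolic constants, due to Babenko \cite{Bab} and Brunnbauer \cite{Bru}. The main difficulty is at the prime $2$, where the spin bordism ring is not polynomial. There we combine the splitting theorems of \cite{ABP}, \cite{St} and \cite{HJ} with an explicit piece of the Kummer surface.

\section{The $F$-Structure on a Singular Boundary}\label{sec:F}

We begin by fixing the bordism theories and the geometric structures to be used.

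\begin{defn}\label{def:type}
Let $X$ be a CW complex. A \emph{type} over $X$ is a fibration $B\to BO$ of one of two kinds.
\begin{itemize}
\item[(O)] Given $w_1\in H^1(X;\bZ/2)$, let $B$ be the homotopy pull-back of $X\to K(\bZ/2,1)\leftarrow BO$.
\item[(S)] Given also $w_2\in H^2(X;\bZ/2)$, let $B$ be the homotopy pull-back of $X\to K\leftarrow BO$, where $K=K(\bZ/2,1)\times K(\bZ/2,2)$.
\end{itemize}
Thus a $B$-manifold is a manifold $N$ with a map $f\co N\to X$ and an identification of $f^*w_1$ (and, in case (S), of $f^*w_2$) with the corresponding normal Stiefel--Whitney class. Let $MB$ be the Thom spectrum and $\Omega^B_n=\pi_n(MB)$. If the classes $w_i$ vanish, this is $\Omega^{SO}_n(X)$ or $\Omega_n^{\mathrm{Spin}}(X)$. We write
\[
h\co\Omega^B_n\to H_n(X;\bZ^w),\qquad h[N,f]=f_*[N],
\]
where $\bZ^w$ is the local system defined by $w_1$. This is the edge homomorphism of the twisted Atiyah--Hirzebruch spectral sequence.

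Cartesian product makes $MB$ a module over $\MSO$ in case (O) and over $\MSpin$ in both cases. So a map $\varphi$ from a spectrum $Z$ to the relevant ring spectrum induces a homomorphism
\[
\varphi_*\co\pi_n(MB\wedge Z)\to\Omega_n^B .
\]
\end{defn}

\begin{defn}\label{def:F}
An \emph{$F$-structure} (\cite{CG}, \cite{PP}) on a closed manifold $N$ consists of a finite open cover $\{U_a\}$, finite normal coverings $\widetilde U_a\to U_a$, and smooth actions of tori of positive dimension on the $\widetilde U_a$. Each action has finite kernel on every component and is normalized by the deck group. Each $U_a\cap U_b$ is invariant under both actions, and their generating vector fields commute there. (After composition with a power map of the torus, the actions then lift to commuting actions on the common coverings of the intersections.) Fixed points are allowed.

A map defined on $N$ is \emph{invariant} if it is constant on the orbits of all these actions. Given $b\co X\to X_0$, a class in $\Omega_n^B$ is \emph{collapsible over $X_0$} if it has a representative $(N,f)$ with an $F$-structure for which $bf$ is invariant. These classes form a subgroup. Until Proposition \ref{prop:circle}, $b$ will be the identity of $X$.
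\end{defn}

\begin{rem}\label{rem:average}
After the charts are shrunk slightly, there are a Riemannian metric and a subordinate partition of unity $\{\chi_a\}$ which are invariant under all the actions. They are obtained by averaging over the tori one after another (\cite{CG}, \S1). The same averaging approximates an invariant map to a closed submanifold of Euclidean space by a smooth invariant map.
\end{rem}

Let $G=PSp(3)$, acting on $\HP^2$. The universal $\HP^2$-bundle over $BG$ is a family of spin manifolds, and defines a map $t\co\Sigma^8BG_+\to\MSpin$ (see \cite{St}). The homomorphism $t_*$ sends a $B$-manifold with a principal $G$-bundle to the total space of the associated $\HP^2$-bundle.

\begin{prop}\label{prop:HP}
Every class in the image of $t_*$ is collapsible over $X$.
\end{prop}
\begin{demo}
Let $T$ be a maximal torus of $G$ and $NT$ its normalizer. Since $\chi(G/NT)=1$, the Becker--Gottlieb transfer \cite{BG} shows that $BNT_+\to BG_+$ is stably split surjective. So the class is represented by $P\times_{NT}\HP^2$, for a principal $NT$-bundle $P$ over a $B$-manifold. The torus $T$ acts along the fibers of the finite normal covering $P\times_T\HP^2$, and the Weyl group normalizes this action. The map to $X$ factors through the base.
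\end{demo}

\begin{prop}\label{prop:Sigma}
Let $\Sigma=(P_1,\dots,P_r)$ be closed spin manifolds with $F$-structures. If a closed $B$-manifold $M$ bounds a $B$-manifold with singularities $\Sigma$, then $[M]\in\Omega_n^B$ is collapsible over $X$.
\end{prop}
\begin{demo}
The hypothesis (see \cite{Baas}) provides a compact $B$-manifold $W$ with corners, with
\[
\partial W=M\amalg(\partial_1W\cup\dots\cup\partial_rW).
\]
The face $\partial_iW$ has a collar $V_i\cong\beta_iW\times P_i\times[0,1)$, on which the map to $X$ does not depend on the $P_i$-coordinate. These product decompositions are compatible on intersections, so that $V_i\cap V_j\cong\beta_{ij}W\times P_i\times P_j\times[0,1)^2$, and so on.

Let $\tau_i\co W\to[0,1]$ be a smooth function of the $i$-th collar coordinate which vanishes on $\partial_iW$, has positive derivative wherever $\tau_i<1$, and equals $1$ outside half the collar. Then $\frac12$ is a regular value of $\tau=\tau_1\cdots\tau_r$, and $\{\tau\ge\frac12\}$ is a smooth $B$-bordism between $M$ and $N=\tau^{-1}(\frac12)$.

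The sets $N\cap V_i$ cover $N$. Since $\tau$ does not depend on the $P_i$-coordinate in $V_i$, we have compatible decompositions
\[
N\cap V_i\cong A_i\times P_i,\qquad N\cap V_i\cap V_j\cong A_{ij}\times P_i\times P_j .
\]
Take as charts the sets $A_i\times U$, where $U$ is a chart of $P_i$. Actions coming from different indices $i$ take place in different factors, so they preserve the overlaps and commute. The map to $X$ is invariant.
\end{demo}

A compact oriented $\bZ/2$-manifold $V^{a+1}$, with $\partial V=F\amalg F$, defines a map from the Moore spectrum $S^a\cup_2e^{a+1}$ to $\MSO$.

\begin{prop}\label{prop:Moore}
Suppose the circle acts on $V$, non-trivially on each component, and by the same action on the two copies of $F$. Let $\varphi\co S^a\cup_2e^{a+1}\to\MSO$ be the associated map. In case \textup{(O)}, every class in the image of $\varphi_*$ is collapsible over $X$.
\end{prop}
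\begin{demo}
A class in the domain of $\varphi_*$ is given by a compact $B$-manifold $A$ with $\partial A=C\amalg C$. Its image is $(A\times F)\cup(C\times V)$, mapped to $X$ through $A$ and $C$. The circle acts on the second factors.
\end{demo}

\section{The $F$-Structure Attached to $\eta$}\label{sec:eta}

Products with $\eta$ obviously collapse. We shall also need the classes that arise from the relation $2\eta=0$ and from the vanishing of the bracket $\langle\eta,2,\eta\rangle$ in spin bordism. All of these come from one finite spectrum.

\begin{defn}\label{def:Q}
Let $\bZ/2$ act on $S^1\subset\bC$ by conjugation. If $\sigma$ is a real line bundle over $A$, with double cover $\widetilde A$, put
\[
E_A=(\widetilde A\times S^1)/(\bZ/2).
\]
Conjugation changes the sign of the invariant vector field on $S^1$. So this field identifies the vertical tangent bundle of $E_A\to A$ with the pull-back of $\sigma$, and gives each fiber the non-bounding framing. For $A=\RP^3$ and $\sigma$ the tautological bundle, the transfer is therefore a stable map
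\[
\lambda\co\RP^4=(\RP^3)^\sigma\to S^0
\]
whose restriction to the bottom cell is $\eta$.

The bundle $T\RP^2\oplus\bR\oplus\sigma\cong4\sigma$ is trivial. With a choice of trivialization, $\RP^2\subset\RP^3$ defines a stable map $\gamma\co S^3\to\RP^4$. Let $Q$ be its mapping cone. The composite $\lambda\gamma$ is represented by the $3$-manifold
\[
E=E_{\RP^2}=(S^2\times S^1)/\bigl((v,z)\sim(-v,\bar z)\bigr).
\]
Rotation of $S^2$ about an axis defines a circle action $\rho$ on $E$.
\end{defn}

\begin{prop}\label{prop:filling}
With any orientation and spin structure, $E$ bounds a compact spin manifold $V$ over which $\rho$ extends.
\end{prop}
\begin{demo}
The action extends to the orbifold $(D^3\times S^1)/(\bZ/2)$. This has two singular points $(0,\pm1)$, modeled on $\bR^4/\{\pm1\}$. Remove small invariant neighborhoods of them and call the result $V_0$. Cutting $V_0$ along the image of $D^3\times\{i\}$ exhibits it as the boundary connected sum of two copies of $\RP^3\times[0,1]$. So $E\cong\RP^3\#\RP^3$, and $V_0$ is obtained from $E\times[0,1]$ by attaching a $3$-handle. Hence the spin structure extends over $V_0$.

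Near a singular point, $\rho$ fixes one plane in $\bR^4$ and rotates the orthogonal plane. It thus preserves two complex structures, which differ by a sign on the fixed plane and induce opposite orientations. For either of them, $\rho$ extends to the blow-up of $\bC^2/\{\pm1\}$. This gives two equivariant fillings of the oriented manifold $\RP^3$, the disk bundles over $S^2$ of Euler numbers $2$ and $-2$. Both are spin. They induce different spin structures on $\RP^3$, since otherwise we could glue them to obtain a closed spin $4$-manifold of signature $\pm2$, contrary to Rokhlin's theorem. As $\RP^3$ has only two spin structures, one of the fillings matches $V_0$. Insert it at each singular point.
\end{demo}

\begin{rem}
The Kummer surface is the union of $E_A$ and eight pieces of the form $V$, where $A$ is the quotient by $\pm1$ of $T^3$ with eight balls removed. The next proof therefore gives it an $F$-structure. That K3 surfaces have $F$-structures is known from \cite{PP}.
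\end{rem}

From now on cohomology has $\bZ/2$ coefficients. We write $\cA$ for the Steenrod algebra and $\cA(1)$ for the subalgebra generated by $Sq^1$ and $Sq^2$.

\begin{prop}\label{prop:Q}
As an $\cA(1)$-module, $H^*(Q)\cong\Sigma\,\cA(1)/\cA(1)Sq^2$. There is a map $\varphi_0\co Q\to\MSpin$, equal to $\eta$ on the bottom cell, such that every class in the image of $(\varphi_0)_*$ is collapsible over $X$.
\end{prop}
\begin{demo}
By the Thom isomorphism, $\gamma$ is non-zero on $H^3$. So $H^*(Q)$ is the submodule of $\widetilde H^*(\RP^4)$ spanned by $x$, $x^2=Sq^1x$ and $x^4=Sq^2Sq^1x$. This is the stated module.

Give $E$ the spin structure coming from $\lambda\gamma$ and choose $V$ as in Proposition \ref{prop:filling}. It defines an extension $\varphi_0$ of $\RP^4\to S^0\to\MSpin$ over $Q$.

By transversality, a class in $\pi_n(MB\wedge Q)$ is given by a closed $B$-manifold $C^{n-4}$ and a compact manifold $A^{n-1}\to X\times\RP^3$ with a $B$-structure on the total space of $\sigma|_A$, such that $\partial A=C\times\RP^2$ with the product map and the product structure. Its image under $(\varphi_0)_*$ is
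\[
N=E_A\cup_{C\times E}(C\times V),
\]
mapped to $X$ through $A$ and $C$.

We use two charts. The first is $E_A$ together with a $\rho$-equivariant open collar of $C\times E$ in $C\times V$. On its double cover we rotate the factor $S^1$, and the deck transformation inverts this action. The second is $C\times\operatorname{int}V$, with the action $\rho$. On the overlap $C\times E\times(0,1)$ one action rotates $S^1$ and the other rotates $S^2$, so they commute. The map to $X$ is invariant under both.
\end{demo}

\section{Three Bordism Theorems}\label{sec:bordism}

Throughout this section $B$ is a type over $X$, and $z\in\Omega_n^B$ satisfies $h(z)=0$. The first argument follows the pattern of \cite{Fu}, with the K3 surface added to the list of singularities.

\begin{thm}[away from $2$]\label{thm:odd}
For some $k$, the class $2^kz$ is collapsible over $X$.
\end{thm}
\begin{demo}
The ring $\Omega_*^{\mathrm{Spin}}[\frac12]\cong\Omega_*^{SO}[\frac12]$ is polynomial over $\bZ[\frac12]$ on spin manifolds $P_i$ of dimension $4i$, $i\ge1$ \cite{Sto}. We may take $P_1$ to be the K3 surface, so that $\widehat A(P_1)=2$. For $i\ge2$, replacing $[P_i]$ by $2^i[P_i]-\widehat A(P_i)[P_1]^i$ makes its $\widehat A$-genus zero. By Kreck and Stolz \cite{KS}, a spin bordism class of dimension $4i$ with vanishing $\widehat A$-genus is represented by an $\HP^2$-bundle with structure group $G$. So by Proposition \ref{prop:HP} we may assume that every $P_i$ has an $F$-structure.

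Choose $r\ge n/4$ and put $\Sigma=(P_1,\dots,P_r)$. Bordism of $B$-manifolds with singularities $\Sigma$ is a twisted homology theory $\Omega^{B,\Sigma}_*$, constructed as in \cite{Baas}. Since $\Sigma$ is a regular sequence after $2$ is inverted, Baas's exact sequences show that the coefficients of $\Omega_*^{B,\Sigma}[\frac12]$ are $\bZ[\frac12][P_{r+1},P_{r+2},\dots]$. These vanish in degrees $1,\dots,n$. Thus the edge homomorphism
\[
\Omega_n^{B,\Sigma}[\tfrac12]\to H_n(X;\bZ^w[\tfrac12])
\]
is injective. By naturality, some $2^kz$ vanishes in $\Omega_n^{B,\Sigma}$, and Proposition \ref{prop:Sigma} applies.
\end{demo}

\begin{thm}[the oriented case at $2$]\label{thm:SO}
In case \textup{(O)}, an odd multiple of $z$ is collapsible over $X$.
\end{thm}
\begin{demo}
We use the following facts from \cite{Wall} and \cite{Sto}, Chapters VIII and IX. Localized at $2$, $\MSO$ is a wedge of Eilenberg--Mac\,Lane spectra, and $\Omega_*^{SO}$ modulo torsion is polynomial on the $\CP^{2k}$. All torsion has order $2$. It is spanned by regular fibers $F$ of maps $W\to S^1$ representing $w_1(W)$, where $W$ runs over the products of Wall's generators. These generators are the $\CP^{2^j}$, certain orientable Dold manifolds
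\[
(S^m\times\CP^l)/\bigl((v,y)\sim(-v,\bar y)\bigr),\qquad l\ge2,
\]
and the mapping tori of the involutions of these Dold manifolds induced by a reflection of $S^m$. The map $W\to S^1$ is the product of the projections of the mapping torus factors.

The real rotations $SO(2)\subset U(l+1)$ commute with conjugation. So they act on every generator, preserving the map to $S^1$. Let them act on one factor of $W$, and cut $W$ open along $F$. The result is a $\bZ/2$-manifold as in Proposition \ref{prop:Moore}.

Choose a basis of the torsion from among these manifolds $F$. Let $Z$ be the wedge of the corresponding Moore spectra and of one sphere for each non-constant monomial in the $\CP^{2k}$. Let $\varphi\co Z\to\MSO$ be the resulting map. Since projective spaces also have circle actions, the image of $\varphi_*$ is collapsible over $X$.

Now localize at $2$ and let $s\co H\bZ\to\MSO$ be the inclusion of the bottom summand. The homotopy of $H\bZ\wedge Z$ is generated by the bottom cells of the summands of $Z$. So the product of $s$ and $\varphi$ maps it isomorphically onto $\pi_{>0}(\MSO)$, and
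\[
H\bZ\wedge Z\longrightarrow\MSO\longrightarrow H\bZ
\]
is a cofiber sequence. Smash it with the Thom spectrum $X^w$ of a virtual bundle of rank $0$ with first Stiefel--Whitney class $w_1$. We have $MB\simeq X^w\wedge\MSO$, and the second map induces $h$. So $z$ lies in the localized image of $\varphi_*$.
\end{demo}

\begin{thm}[the spin case at $2$]\label{thm:spin}
In case \textup{(S)}, an odd multiple of $z$ is collapsible over $X$.
\end{thm}
\begin{demo}
Localize all spectra at $2$, and write $\langle m\rangle$ for the $(m-1)$-connected cover. Let $\alpha\co\MSpin\to\ko$ be the Atiyah--Bott--Shapiro map. We need three splitting theorems.
\begin{enumerate}
\item (Anderson--Brown--Peterson \cite{ABP}.) There is a decomposition of finite type $\MSpin\simeq\ko\vee\bigvee_{j\ge1}E_j$, in which the projection to $\ko$ is $\alpha$. Each $E_j$ is a positive suspension of $\ko$, $\ko\langle2\rangle$ or $H\bZ/2$.
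\item (Stolz \cite{St}.) The module map $\MSpin\wedge\Sigma^8BG_+\to\MSpin$ defined by $t$ factors through a split surjection onto the homotopy fiber of $\alpha$.
\item (Hebestreit--Joachim \cite{HJ}.) Let $\mathbf M$ be the parametrized $\MSpin$-module over $K$, with fiber $\MSpin$, for which $\mathbf M_n(X)=\Omega^B_n$. The decomposition in (1) extends to $\mathbf M$. In particular there are a parametrized spectrum $\mathbf k$ with fiber $\ko$ and a map $s\co\mathbf k\to\mathbf M$ which is an isomorphism on $\pi_0$ of the fibers.
\end{enumerate}
When $w_1=w_2=0$, only (1) and (2) are needed.

Put $E_0=\ko\langle1\rangle$, so that $\MSpin\langle1\rangle\simeq\bigvee_{j\ge0}E_j$. Up to suspension, $H^*(E_j)=\cA\otimes_{\cA(1)}N_j$, with $N_j$ as follows (see \cite{Sto}, Chapter XI):
\[
\begin{array}{c|cccc}
E_j&\ko\langle1\rangle&\ko&\ko\langle2\rangle&H\bZ/2\\ \hline
N_j&\cA(1)/\cA(1)Sq^2&\bZ/2&\cA(1)/\cA(1)Sq^3&\cA(1)
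\end{array}
\]
For each $j$ we choose a finite spectrum $Z_j$, with $H^*(Z_j)\cong N_j$ over $\cA(1)$, and a map $\varphi_j\co Z_j\to\MSpin$ carrying the bottom cell to the bottom cell of $E_j$. For $j=0$ we take $Q$ and the map of Proposition \ref{prop:Q}. For $j\ge1$ we take a suspension of one of the following maps into $E_j$.
\begin{itemize}
\item For $\ko$, take the bottom cell.
\item A minimal cell structure on $\ko\langle2\rangle$ has one cell in each of the dimensions $2,3,4,5$. Take these, together with one $6$-cell on which $Sq^2Sq^2$ of the bottom class is non-zero. This is the familiar ``joker.''
\item For $H\bZ/2$, take a finite spectrum whose cohomology is free of rank one over $\cA(1)$, which exists by \cite{DM}, and its bottom cohomology class.
\end{itemize}
For $j\ge1$ the composite $\alpha\varphi_j$ is null. By (2), $\varphi_j$ factors through $\MSpin\wedge\Sigma^8BG_+$, so the image of $(\varphi_j)_*$ lies in the localized image of $t_*$. Put $Z=\bigvee_{j\ge0}Z_j$ and $\varphi=\bigvee\varphi_j$. By Propositions \ref{prop:HP} and \ref{prop:Q}, it suffices to show that $z$ is in the image of $\varphi_*$.

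Since $Z$ is $0$-connected, the composite
\[
\mathbf k\wedge Z\stackrel{s\wedge1}{\longrightarrow}\mathbf M\wedge Z\stackrel{1\wedge\varphi}{\longrightarrow}\mathbf M\wedge\MSpin\longrightarrow\mathbf M
\]
lifts to a map $\Phi$ into the fiberwise cover $\mathbf M\langle1\rangle$. We claim that $\Phi$ is an equivalence. This can be checked on a fiber, where it is a map
\[
\bigvee_{j\ge0}\ko\wedge Z_j\longrightarrow\bigvee_{j\ge0}E_j .
\]
Because $H^*(\ko)=\cA\otimes_{\cA(1)}\bZ/2$, we have $H^*(\ko\wedge Z_j)\cong\cA\otimes_{\cA(1)}H^*(Z_j)$. This is a cyclic $\cA$-module, abstractly isomorphic to $H^*(E_j)$. In particular, the $\cA$-module indecomposables in the cohomology of the source are detected on the bottom cells of the summands $\ko\wedge Z_j$. Since $s$ is an isomorphism on $\pi_0$, the generator of $H^*(E_i)$ is non-zero on the $j$-th of these cells exactly when $i=j$. Hence $\Phi^*$ is surjective on indecomposables, and so surjective. The two sides have the same finite dimension in each degree, so $\Phi^*$ is bijective. Both spectra are connective and of finite type, and the claim follows.

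The cofiber of $\mathbf M\langle1\rangle\to\mathbf M$ represents homology with coefficients in $\bZ^w$. So $z$ comes from $\mathbf M\langle1\rangle_n(X)$, hence from $(\mathbf k\wedge Z)_n(X)$, and hence from $(\mathbf M\wedge Z)_n(X)=\pi_n(MB\wedge Z)$.
\end{demo}

\begin{cor}\label{cor:kernel}
For every type $B$ over any CW complex $X$, every class in the kernel of $h\co\Omega_n^B\to H_n(X;\bZ^w)$ is collapsible over $X$.
\end{cor}
\begin{demo}
The collapsible classes form a subgroup, which contains both $2^kz$ and an odd multiple of $z$.
\end{demo}

\section{Applications to the Yamabe Invariant}\label{sec:Yamabe}

We now translate Corollary \ref{cor:kernel} into statements about scalar curvature.

\begin{defn}\label{def:Y}
The \emph{Yamabe invariant} of a closed connected manifold $M^n$, $n\ge3$, is
\[
Y(M)=\sup_{\mathcal C}\ \inf_{g\in\mathcal C}\ \operatorname{vol}(M,g)^{(2-n)/n}\int_M\kappa_g\,d\mathrm{vol}_g ,
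\]
where $\mathcal C$ runs over the conformal classes and $\kappa_g$ is the scalar curvature. Put
\[
I(M)=\bigl|\min(Y(M),0)\bigr|^{n/2},
\]
and extend $I$ additively to disconnected manifolds. Equivalently (see \cite{Ko}, \cite{LeB}), $I(M)$ is the infimum of $\int_M|\min(\kappa_g,0)|^{n/2}\,d\mathrm{vol}_g$ over all metrics $g$.
\end{defn}

\begin{quest}
On how much of the structure of $M$ does $I(M)$ depend?
\end{quest}

Let $\pi=\pi_1(M)$, and let $c\co M\to B\pi$ classify the universal cover $\widetilde M$. The class $w_1(M)$ is pulled back from a unique class on $B\pi$. If $\widetilde M$ is spin, so is $w_2(M)$. We use the same names for these classes on $B\pi$.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\ge5$. Let $N$ be a closed $n$-manifold, possibly empty or disconnected, with a map $f\co N\to B\pi$. Suppose that $f^*w_1(M)=w_1(N)$ and, if $\widetilde M$ is spin, that $f^*w_2(M)=w_2(N)$. If
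\[
f_*[N]=c_*[M]\in H_n(B\pi;\bZ^w),
\]
then $I(M)\le I(N)$. Equality holds if, in addition, $N$ is connected, $f$ is an isomorphism on fundamental groups, and $\widetilde N$ is spin exactly when $\widetilde M$ is.
\end{thm}
\begin{demo}
We use three known results.
\begin{enumerate}
\item A closed manifold with an $F$-structure has non-negative Yamabe invariant \cite{PP}.
\item Surgery in codimension at least $3$ does not increase $I$. This is \cite{PY}, together with \cite{Ko} for connected sums and \cite{GL}, \cite{SY} for components with $Y>0$.
\item Suppose $n\ge5$ and the structure map $M\to B$ is $2$-connected. Then $M$ can be obtained by surgeries of codimension at least $3$ from any non-empty manifold which is $B$-bordant to it (see \cite{EF}, \cite{HJ}).
\end{enumerate}
Let $B$ be the type over $B\pi$ defined by the normal Stiefel--Whitney classes of $M$, of kind (S) if $\widetilde M$ is spin and of kind (O) otherwise. In both cases $\pi_1(B)=\pi$. In the first case $\pi_2(B)=0$. In the second, $\pi_2(B)=\bZ/2$ is hit by a sphere in $M$ on which $w_2$ is non-zero. So $M\to B$ is $2$-connected.

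The hypotheses give $N$ a $B$-structure inducing the given fundamental class, and then $h([M]-[N])=0$. By Corollary \ref{cor:kernel}, $M$ is $B$-bordant to $N\amalg N'$, where $N'$ has an $F$-structure. Adding a sphere, we may assume that $N'$ is non-empty. By (3), (2) and (1),
\[
I(M)\le I(N)+I(N')=I(N).
\]
Under the additional hypotheses the roles of $M$ and $N$ can be exchanged.
\end{demo}

\begin{cor}[homotopy invariance]\label{cor:homotopy}
If $M$ and $M'$ are homotopy equivalent closed connected manifolds of dimension at least $5$, then
\[
\min(Y(M),0)=\min(Y(M'),0).
\]
In particular, if $Y(M)<0$, then $Y(M')=Y(M)$.
\end{cor}
\begin{demo}
Stiefel--Whitney classes are homotopy invariant by Wu's formula. Apply Theorem \ref{thm:main} to the composite $M'\to M\to B\pi$.
\end{demo}

Recall that $M$ is \emph{inessential} if $c_*[M]=0$ in $H_n(B\pi;\bZ^w)$. Taking $N$ empty in Theorem \ref{thm:main} gives the following extension of \cite{Pe}.

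\begin{cor}\label{cor:inessential}
Every inessential closed connected manifold of dimension $n\ge5$ has $Y(M)\ge0$. In particular this holds whenever $\pi_1(M)$ has homological dimension less than $n$.
\end{cor}

\begin{rem}
Both corollaries fail for $n=4$. Complex surfaces of general type have $Y<0$ \cite{LeB}, and the Barlow surface is one of these which is homeomorphic to a rational surface. Nor can the truncation at $0$ be dropped in Corollary \ref{cor:homotopy}, since there are homotopy spheres with no metric of positive scalar curvature \cite{Hit}.
\end{rem}

To treat essential manifolds we allow orbits that are non-trivial in the fundamental group. Let $\Omega_*$ denote untwisted spin or oriented bordism.

\begin{prop}\label{prop:circle}
Let $b\co X\to X_0$ be a map, $L_0$ a complex line bundle over $X_0$, and $q\co S\to X$ the circle bundle of $b^*L_0$. If $z\in\Omega_n(S)$ and $q_*z$ is collapsible over $X_0$, then so is $z$.
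\end{prop}
\begin{demo}
Represent $z$ by $M\to S$. Let $f\co W\to X$ be a bordism from $M$ to a manifold $N$ with an $F$-structure for which $bf|_N$ is invariant, and put $L=f^*b^*L_0$. The map $M\to S$ is a unit section of $L|_M$. By Remark \ref{rem:average}, $L|_N$ is classified by a smooth invariant map to some $\CP^k$. By Sard's theorem, a generic hyperplane gives a section of $L|_N$ which is transverse to zero and has invariant zero set.

Extend this section, the local actions, an invariant metric and the functions $\chi_a$ over a collar $N\times[0,2]$, independently of the collar coordinate $u$. We may assume that $f$ is also independent of $u$. Then extend the metric over $W$, and extend the two sections to a section $s$ of $L$ transverse to zero. Its zero set $C$ has codimension $2$ and oriented normal bundle, and is disjoint from $M$.

Let $D_\varepsilon$ be the open tube of radius $\varepsilon$ about $C$. Choose $\delta$ so small that $D_{3\delta}$ is a tubular neighborhood missing $M$, and that each of its normal disks which meets $\operatorname{supp}\chi_a\times[0,1)$ lies in $U_a\times[0,1)$. The circle acts on $D_{3\delta}$ by rotating the disks. Let $r\co W\to W$ be a radial map, homotopic to the identity, which retracts $D_{2\delta}$ onto $C$ and is the identity outside $D_{3\delta}$. Put
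\[
U_a'=\{u<1,\ \chi_a\circ r>0\}\subset U_a\times[0,1).
\]
On $U_a'$ the $a$-th action carries normal disks to normal disks by orientation-preserving isometries. It therefore commutes with $r$ and with the rotation. It preserves $u$, the tubes $D_\varepsilon$ for $\varepsilon\le3\delta$, all the functions $\chi_{a'}\circ r$, and the map $bfr$. The rotation of $D_{2\delta}$ preserves these as well.

The section $s/|s|$ lifts $f$ to $S$ over $W\smallsetminus D_\delta$. This is a bordism in $S$ from $M$ to a closed manifold $N'$. Round the corner of $N'$ inside $D_{2\delta}\cap\{u<1\}$, using only $u$ and the distance to $C$. Then the sets $N'\cap U_a'$ and $N'\cap D_{2\delta}$ are the charts of an $F$-structure on $N'$. The kernels remain finite, because a non-trivial circle action on a connected manifold cannot fix a hypersurface. Finally, the homotopy from $f|_{N'}$ to $fr|_{N'}$ lifts to $S$, and $bfr$ is invariant.
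\end{demo}

\begin{thm}[cf.\ \cite{BR}]\label{thm:abelian}
Let $M$ be a closed connected oriented manifold of dimension $n\ge5$, which is spin or has non-spin universal cover. If $\pi_1(M)$ is abelian, or is finite with abelian Sylow subgroups, then $Y(M)\ge0$.
\end{thm}
\begin{demo}
As in the proof of Theorem \ref{thm:main}, it is enough to show that every class $z\in\Omega_n(B\pi)$ has a representative with an $F$-structure.

Suppose first that $\pi=\bZ^l\times\bZ/m_1\times\dots\times\bZ/m_k$. Put $X_0=(\CP^\infty)^k$. Then $B\pi$ is the fiber product over $X_0$ of the circle bundles of $l$ trivial line bundles and of the $m_i$-th powers of the $k$ tautological bundles. The map $H_n(B\pi;\bZ)\to H_n(X_0;\bZ)$ factors through the homology of the torsion subgroup of $\pi$, and its target is torsion-free. So it vanishes. By Corollary \ref{cor:kernel}, the image of $z$ in $\Omega_n(X_0)$ is collapsible over $X_0$. Now apply Proposition \ref{prop:circle} a total of $k+l$ times.

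If $\pi$ is finite with Sylow $p$-subgroup $\pi_p$, the transfer shows that $\Omega_n(B\pi_p)\to\Omega_n(B\pi)$ is surjective after localization at $p$. So the images of these maps, over all primes $p$, generate $\Omega_n(B\pi)$, and the abelian case applies to each of them.
\end{demo}

Our last result is the only one which depends on the preprint \cite{OAI}. That paper proves that $\int_M|\min(\kappa_g,0)|^{n/2}\,d\mathrm{vol}_g\ge a_n\|M\|$ for every metric on a closed connected oriented $n$-manifold, $n\ge3$. Here $\|M\|$ is the simplicial volume, and $a_n>0$ depends only on $n$.

\begin{cor}\label{cor:hyperbolic}
Let $M$ be a closed connected oriented manifold of dimension $n\ge5$. Suppose that $\pi_1(M)$ is word hyperbolic and that $H_n(\pi_1(M);\bZ)$ is torsion-free. Then $Y(M)<0$ if and only if $M$ is essential.
\end{cor}
\begin{demo}
One direction is Corollary \ref{cor:inessential}. If $M$ is essential, then $c_*[M]$ is non-zero in real homology. Every real cohomology class of degree at least $2$ on a hyperbolic group is bounded \cite{Min}. So $\|M\|>0$, and the quoted inequality gives $I(M)>0$.
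\end{demo}

\begin{rem}
Theorem \ref{thm:main} turns $I$ into a subadditive function on the group of homology classes represented by manifolds of a given type. We do not compute this function. In particular, we do not decide whether it can be positive on a class of finite order, which would settle whether $Y\ge0$ for all finite fundamental groups if the answer were no. We also do not know whether the hypothesis on $w_2$ in Theorem \ref{thm:main} is necessary.
\end{rem}

\end{document}
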